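\documentclass[11pt,twoside,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\crr}{\operatorname{cr}}
\newcommand{\QM}{\operatorname{QM}}
\newcommand{\di}{\partial_{\infty}}
\newcommand{\sm}{\setminus}
\newcommand{\sub}{\subset}

\begin{document}

\title{Quasisymmetric self-embeddings of Loewner boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
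\maketitle

\begin{abstract}
Kleiner conjectured that if the boundary of a hyperbolic group is a Loewner space,
then every quasisymmetric embedding of the boundary into itself is surjective.
We prove this for all Loewner boundaries of dimension $Q\le 2$. In any dimension,
we prove it when the analytic dimension of the boundary is one, and when its
quasi-M\"obius homeomorphisms have uniformly bounded distortion. The proof rests
on a fact which holds for every Loewner boundary: a uniformly quasiconformal
semigroup of embeddings that contains the group consists of homeomorphisms.
\end{abstract}

\section{Introduction}

A quasi-isometric embedding of a hyperbolic group $G$ into itself induces a
quasisymmetric embedding of the boundary at infinity $\di G$ into itself. A metric
space is {\em quasisymmetrically co-Hopfian} if all of its quasisymmetric
self-embeddings are surjective. Spheres have this property by invariance of domain.
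The standard Sierpi\'nski carpet and Menger curve do not, being self-similar.

By a {\em Loewner boundary} of dimension $Q>1$ we mean the space $Z=\di G$ with an
Ahlfors $Q$-regular, $Q$-Loewner metric which is quasisymmetric to a visual one.
A conjecture of Kleiner, recorded in the problem list \cite{Ka07}, says that every
Loewner boundary is quasisymmetrically co-Hopfian.

A co-Hopfian carpet was constructed by Merenkov \cite{Me10}, and co-Hopfian Menger
curves and Sierpi\'nski spaces by Hakobyan \cite{Ha17}. These spaces are made by
cutting slits, and the proofs use a distinguished fibration which embeddings have
to respect. Kapovich and Lukyanenko \cite{KL12} obtained the quasi-isometric version
of the property for non-uniform rank one lattices in dimensions at least three.
Whether any hyperbolic group boundary other than a sphere is co-Hopfian is stated
as an open question in \cite[sect.~1.3]{Ha17}, cf.\ \cite[Problem~1.11]{KL12}.

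We denote by $\QM(Z)$ the group of all quasi-M\"obius homeomorphisms of $Z$, and
call it {\em uniform} if one distortion function serves for all of its elements.
The {\em analytic dimension} of $Z$ is the dimension of Cheeger's differentiable
structure, see sect.~\ref{subsect:one}. We prove the conjecture in three cases.

\begin{thm}\label{thm:main}
Let $Z=\di G$ be a Loewner boundary of dimension $Q$. Assume one of the following:
\begin{itemize}
\item[(1)] $Q\le 2$;
\item[(2)] the analytic dimension of $Z$ is one;
\item[(3)] the group $\QM(Z)$ is uniform.
\end{itemize}
Then every quasisymmetric embedding $Z\to Z$ is surjective, and every
quasi-isometric embedding $G\to G$ is a quasi-isometry.
\end{thm}

The main step requires none of these assumptions. For the definition of
$K$-quasiconformal embeddings see sect.~\ref{subsect:gradient}.

\begin{thm}\label{thm:semigroup}
Let $Z=\di G$ be any Loewner boundary, and let $S$ be a semigroup of quasisymmetric
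embeddings $Z\to Z$ containing the homeomorphisms induced by $G$. If all elements
of $S$ are $K$-quasiconformal with one and the same $K$, then all of them are
surjective.
\end{thm}

\begin{rem}\label{rem:examples}
The classical Loewner boundaries are spheres, coming from rank one lattices, and
the boundaries of the right-angled Fuchsian buildings $I_{pq}$, $p\ge5$, $q\ge3$,
see \cite{BP99}. The latter are Menger curves, and they satisfy (3) by \cite{BP00}.
Thus the conjecture holds for all of these spaces, and the question above has a
positive answer.
\end{rem}

\begin{rem}\label{rem:open}
We do not prove the conjecture in full. Our arguments show that a counterexample
would have analytic dimension $k$ with $2\le k<Q$, and a non-uniform group $\QM(Z)$,
without being a sphere. We know of no Loewner boundary with these properties.
\end{rem}

{\em Structure of the paper}. Section~\ref{sect:loewner} fixes the properties of $Z$
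that we use. In section~\ref{sect:dilatation}, we show that under (2) or (3) all
quasisymmetric self-embeddings are $K$-quasiconformal with $K$ depending only on $Z$.

The central part is section~\ref{sect:energy}. There we define an energy which is
exactly $G$-invariant and is not increased by elements of $S$. Using it, we find a
maximal map in the closure of $S$. Maximality implies that a Lipschitz function can
be approximately extended to a hole of any embedding from $S$ with almost no energy
in the hole. In section~\ref{sect:holes} we show that this contradicts the Poincar\'e
inequality, and prove both theorems.

\section{Loewner boundaries}
\label{sect:loewner}

\subsection{Basic notions}

We write $|xy|$ for the distance in $Z$ and $B(x,r)$ for open balls, with
$\la B(x,r)=B(x,\la r)$. A {\em distortion function} is a homeomorphism $\eta$ of
$[0,\infty)$ with $\eta(t)\ge t$. An embedding $f:Z\to Z$ is
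$\eta$-{\em quasisymmetric} if
$$|f(x)f(y)|\le\eta(|xy|/|xz|)\,|f(x)f(z)|$$
whenever $x\ne z$. It is $\eta$-{\em quasi-M\"obius} if $\crr(f(q))\le\eta(\crr(q))$
for every $q=(x_1,x_2,x_3,x_4)$ with $x_1\ne x_4$, $x_2\ne x_3$, where
$$\crr(q)=\frac{|x_1x_3|\,|x_2x_4|}{|x_1x_4|\,|x_2x_3|}.$$
For compact $Z$ these two classes of embeddings coincide. Moreover, suppose that
$f_n$ are $\eta$-quasi-M\"obius, and each $f_n$ takes some $c$-separated triple to
a $c$-separated triple, with $\eta$ and $c>0$ fixed. Then a subsequence converges
uniformly to a quasi-M\"obius embedding, see \cite{Va85}, \cite{BK02}.

A Borel function $g\ge0$ is an {\em upper gradient} of a map $u$ from $Z$ to a metric
space if $|u(x)u(y)|\le\int_\gamma g\,ds$ for every rectifiable curve $\gamma$ with
ends $x$, $y$. It is a {\em weak} upper gradient if this holds outside a curve family
of $Q$-modulus zero. A map with a weak upper gradient in $L^Q$ has a minimal one,
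which is an $L^Q$-limit of upper gradients. For a Lipschitz map, the function
$$\Lip u(x)=\limsup_{y\to x}|u(x)u(y)|/|xy|$$
is an upper gradient. For these facts and Fuglede's lemma see \cite{HKST15}. We denote
by $W$ the space of {\em continuous} functions $u:Z\to\R$ having an upper gradient in
$L^Q$, and by $g_u$ the minimal weak upper gradient of $u\in W$.

\subsection{Standing properties}

From now on, $Z=\di G$ is a Loewner boundary of dimension $Q>1$ with $\diam Z=1$,
and $\mu$ is the Hausdorff $Q$-measure normalized by $\mu(Z)=1$. The space $Z$ is
compact, connected and locally path connected, and it has the following properties.

\begin{itemize}
\item[(A)] Ahlfors regularity: $C_A^{-1}r^Q\le\mu(B(x,r))\le C_Ar^Q$ for $0<r\le2$.

\item[(P)] Poincar\'e inequality: there are $1\le P<Q$ and $C$, $\la\ge1$ such that
$$\fint_B|u-u_B|\,d\mu\le Cr\Big(\fint_{\la B}g^P\,d\mu\Big)^{1/P}$$
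for every ball $B$ of radius $r$ and every $u\in W$ with a weak upper gradient $g$.
Here $u_B$ is the mean value of $u$ over $B$.

\item[(G)] Group action: there are $\eta$ and $\de>0$ such that $G$ acts by
$\eta$-quasi-M\"obius homeomorphisms, and every triple of distinct points is taken
to a $\de$-separated triple by some element of $G$.
\end{itemize}

Property (P) with $P=Q$ and quasiconvexity of $Z$ are proved in \cite{HK98}, and the
improvement to $P<Q$ is the theorem of Keith and Zhong \cite{KZ08}. For (G) see
\cite{Pa96}, \cite{BK02}.

\subsection{Blowing up small balls}

Given $x\in Z$ and $0<r\le1/2$, by connectedness there are $x_1$, $x_2$ with
$|xx_1|=r/2$, $|xx_2|=r$. We fix $\gamma_{x,r}\in G$ which takes $T=\{x,x_1,x_2\}$ to a
$\de$-separated triple. The following is a form of the well known conformal elevator,
cf.\ \cite[sect.~5]{BK02}.

\begin{lem}\label{lem:elevator}
Let $\gamma=\gamma_{x,r}$, $L\ge2$ and $y$, $y'\in Z$.
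\begin{itemize}
\item[(a)] If $y$, $y'\notin B(x,Lr)$, then $|\gamma(y)\gamma(y')|\le\eta(4/L)/\de$.
\item[(b)] If $y\in B(x,Lr)$ and $|yy'|\ge r/L$, then $|\gamma(y)\gamma(y')|\ge c(L)>0$.
\item[(c)] If $|yy'|\le r/8$, then $|\gamma(y)\gamma(y')|\le\eta(48|yy'|/r)/\de$.
\end{itemize}
\end{lem}

\begin{proof}
Put $d=|\gamma(y)\gamma(y')|$.

(a) We have $|yx_2|\ge|yx|/2$ and $|yy'|\le|yx|+|xy'|$. Thus $\crr(y,x,y',x_2)\le4/L$,
while the cross-ratio of the image is at least $\de d$.

(b) We may assume $d<\de/4$. There are distinct $a$, $b\in T$ whose images are at
distance at least $\de/2$ from $\gamma(y)$. Since $|ab|\ge r/2$, we have
$$\crr(y,b,a,y')=\frac{|ya|\,|by'|}{|yy'|\,|ab|}\le 2(L+1)(1+L(L+1)),$$
while the cross-ratio of the image is at least $\de^2/(8d)$.

(c) There are distinct $a$, $b\in T$ at distance at least $r/4$ from $y$. Then
$\crr(y,a,y',b)\le48|yy'|/r$, and the cross-ratio of the image is at least $\de d$.
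\end{proof}

\subsection{Consequences of the Poincar\'e inequality}
\label{subsect:poincare}

By (A), (P) and H\"older's inequality, for balls $B$ of radius at most 2 we have
\begin{equation}\label{eq:poincare}
\fint_B|u-u_B|\,d\mu\le C\Big(\int_{\la B}g^Q\,d\mu\Big)^{1/Q}.
\end{equation}
We use three standard facts.

\begin{itemize}
\item[(i)] A uniformly bounded sequence $u_n\in W$ with $g_{u_n}$ bounded in $L^Q$ has
a subsequence converging in $L^1$, see \cite[Theorem~8.1]{HaK00}.

\item[(ii)] Suppose that $u_n\in W$ converge to $u$ in $L^1$, and weak upper gradients
$g_n$ of $u_n$ converge weakly in $L^Q$ to $g$. Then the pair $(u,g)$ satisfies
(\ref{eq:poincare}). This follows from Mazur's lemma by passing to convex combinations.

\item[(iii)] For $p\in Z$ and $0<\ep<1/2$, the Lipschitz function
$$\chi_{p,\ep}(x)=\min\Big\{1,\ \frac{\ln^+(\ep/|px|)}{\ln(1/\ep)}\Big\}$$
equals 1 near $p$ and vanishes outside $B(p,\ep)$. By (A),
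$$\int(\Lip\chi_{p,\ep})^Q\,d\mu\le C(\ln(1/\ep))^{1-Q}\to0\quad\text{as }\ep\to0.$$
\end{itemize}

The next lemma is a version for families of functions of an estimate from
\cite[sect.~4]{Ch99}.

\begin{lem}\label{lem:family}
There is $C_0=C_0(Z)$ such that for any sequence of functions $v_i:Z\to\R$ with a common
Lipschitz constant $\Lambda$, and for almost every $x$,
$$\limsup_{y\to x}\ \sup_i\frac{|v_i(x)-v_i(y)|}{|xy|}\le C_0\sup_i\Lip v_i(x).$$
\end{lem}

\begin{proof}
The function $g=\sup_i\Lip v_i\le\Lambda$ is an upper gradient of every $v_i$. Let $x$ be
a Lebesgue point of $g^Q$, fix $m\in\N$, and put $r=|xy|$. We apply (\ref{eq:poincare})
to the balls $B=B(x,2^{-j}r)$, $-1\le j\le m$, and $B=B(y,2^{-j}r)$, $0\le j\le m$.
As $y\to x$, the mean value of $g^Q$ over each $\la B$ tends to $g(x)^Q$. Summing the
differences of consecutive mean values of $v_i$, we obtain
$$|(v_i)_{B(x,2^{-m}r)}-(v_i)_{B(y,2^{-m}r)}|\le C_0r\,(g(x)+o(1))$$
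uniformly in $i$, with $C_0$ independent of $m$. These two mean values differ from
$v_i(x)$, $v_i(y)$ by at most $2^{-m}\Lambda r$. It remains to let $y\to x$ and then
$m\to\infty$.
\end{proof}

The proof of the following lemma is the covering argument of \cite[sect.~5]{HK98}.

\begin{lem}\label{lem:trace}
Let a pair $u\in L^1$, $g\in L^Q$ satisfy (\ref{eq:poincare}), and let $g=0$ almost
everywhere on a nonempty connected open set $U$. Then there is $a\in\R$ such that for
every $p\in\partial U$
$$\lim_{t\to0}\fint_{B(p,t)}|u-a|\,d\mu=0.$$
\end{lem}

\begin{proof}
By (\ref{eq:poincare}) and connectedness, $u$ equals a constant $a$ almost everywhere on
$U$. Since $U$ is path connected, for small $t$ there is a continuum $I\sub U\cap B(p,t)$
with $\diam I\ge t/2$. Let $m$ be the integral of $g^Q$ over $B(p,(2\la+1)t)$.

There is $y\in I$ such that
$$\int_{B(y,s)}g^Q\,d\mu\le 40\,ms/t\quad\text{for all } s\le2\la t.$$
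Indeed, otherwise $m>0$, and we find disjoint balls $B(y_i,s_i)$ violating this inequality
such that the balls $B(y_i,5s_i)$ cover $I$. Then $\diam I\le10\sum s_i\le t/4$, a
contradiction.

Since $y\in U$, the mean values of $u$ over the balls $B(y,2^{1-j}t)$, $j\ge0$, equal $a$
for large $j$. Summing (\ref{eq:poincare}) over these balls, we obtain
$$\fint_{B(y,2t)}|u-a|\,d\mu\le C\sum_{j\ge0}(2^{-j}m)^{1/Q}\le C'm^{1/Q}.$$
Finally, $B(p,t)\sub B(y,2t)$, and $m\to0$ as $t\to0$.
\end{proof}

\section{Dilatation of embeddings}
\label{sect:dilatation}

\subsection{Upper gradient of an embedding}
\label{subsect:gradient}

Let $f:Z\to Z$ be an $\eta_f$-quasisymmetric embedding. For $0<t\le1/2$ we put
$$L_t(x)=\sup_{|xy|<t}|f(x)f(y)|,\qquad l_t(x)=\min_{|xy|\ge t}|f(x)f(y)|,$$
$$H_f(x)=\limsup_{t\to0}\frac{L_t(x)}{l_t(x)},\qquad
J_f(x)=\lim_{t\to0}\frac{\mu(f(B(x,t)))}{\mu(B(x,t))}.$$
By differentiation of measures, $J_f$ exists and is finite almost everywhere, and
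$\int_AJ_f\,d\mu\le\mu(f(A))$ for Borel sets $A$.

We say that $f$ is $K$-{\em quasiconformal} if it has a weak upper gradient in $L^Q$, and
the minimal one $\rho_f$ satisfies
\begin{equation}\label{eq:qc}
\int_A\rho_f^Q\,d\mu\le K\mu(f(A))
\end{equation}
for all Borel sets $A$. This is equivalent to $\rho_f^Q\le KJ_f$ almost everywhere, and it
implies $f_*(\rho_f^Q\mu)\le K\mu$.

If $g$ is an upper gradient of $u\in W$, then $(g\circ f)\rho_f$ is a weak upper gradient of
$u\circ f$. Letting $g\to g_u$ in $L^Q$, we see that (\ref{eq:qc}) gives $u\circ f\in W$ and
\begin{equation}\label{eq:chain}
f_*(g_{u\circ f}^Q\,\mu)\le Kg_u^Q\,\mu.
\end{equation}

The following lemma is known, see \cite{HK98}, \cite{HKST01}, \cite{Ty01}. We include the
argument because we do not assume that $f(Z)$ is Ahlfors regular.

\begin{lem}\label{lem:sobolev}
Every quasisymmetric embedding $f:Z\to Z$ is $K_f$-quasiconformal for some $K_f$, and
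$\rho_f\le4\Lip f$ almost everywhere. Moreover, there is $c_f>0$ such that
$\mu(f(B(x,t)))\ge c_fL_t(x)^Q$ for all $x\in Z$, $t\le1/2$.
\end{lem}

\begin{proof}
Put $\rho_t=L_t/t$. We divide a rectifiable curve of length at least $t$ into arcs with
lengths in $[t/2,t)$. The distance between the images of the ends of such an arc is at most
$2L_t(z)$ for each point $z$ of the arc. Thus $4\rho_t$ satisfies the upper gradient
inequality for $f$ on that curve.

Let $\{x_i\}$ be a maximal $t$-separated subset of a compact set $A$. On $B(x_i,t)$ we have
$L_t\le2\eta_f(2)\,l_t(x_i)$. The balls $B(f(x_i),l_t(x_i)/2)$ are disjoint, they are centered
on $f(A)$, and their radii tend to zero uniformly with $t$. Hence by (A)
$$\limsup_{t\to0}\int_A\rho_t^Q\,d\mu\le C\eta_f(2)^Q\mu(f(A)).$$
In particular, $\rho_t$ has a weak limit $\rho$ in $L^Q$ along a sequence $t\to0$. By the
lemmas of Mazur and Fuglede, $4\rho$ is a weak upper gradient of $f$, and
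$\rho\le\limsup_{t\to0}\rho_t=\Lip f$ almost everywhere. The last display gives (\ref{eq:qc})
for compact and hence for Borel sets.

For the last assertion, take $y$ with $|xy|=t/(2\la)$, and put $d=|f(x)f(y)|$. Then
$d\ge L_t(x)/\eta_f(2\la)$. For some small $\kappa>0$ depending only on $\eta_f$ and $\la$, the
function $u(z)=|f(x)f(z)|$ is at most $d/4$ on $B(x,\kappa t)$ and at least $3d/4$ on
$B(y,\kappa t)$. Now, (\ref{eq:poincare}) for $u$, $\rho_f$ on $B(x,t/\la)$ together with
(\ref{eq:qc}) gives $d^Q\le C_f\,\mu(f(B(x,t)))$.
\end{proof}

Let $D_f$ be the set of $x\in Z$ for which $0<J_f(x)<\infty$ and $f(x)$ is a density point of
$f(Z)$.

\begin{lem}\label{lem:H_to_K}
If $H_f\le H$ almost everywhere on $D_f$, then $f$ is $K$-quasiconformal with $K=(4H)^QC_A^2$.
\end{lem}

\begin{proof}
Almost every point of $f(Z)$ is its density point. Thus $J_f=0$, and hence $\rho_f=0$ by
Lemma~\ref{lem:sobolev}, almost everywhere outside $D_f$.

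The set $f(B(x,t))$ contains $f(Z)\cap B(f(x),l_t(x))$. Thus for $x\in D_f$ we have
$l_t(x)^Q\le(C_A+o(1))\,\mu(f(B(x,t)))$ as $t\to0$. If in addition $H_f(x)\le H$, this gives
$\Lip f(x)^Q\le H^QC_A^2J_f(x)$. It remains to use $\rho_f\le4\Lip f$.
\end{proof}

\subsection{Uniform groups}

Here we blow up an embedding at a density point, as it is done in the proofs of rigidity
theorems of Mostow type, see \cite{Tu86}, \cite{BK02}.

\begin{pro}\label{pro:uniform}
If the group $\QM(Z)$ is uniform, then there is $K$ such that every quasisymmetric embedding
$f:Z\to Z$ is $K$-quasiconformal.
\end{pro}

\begin{proof}
We may assume that the function $\eta$ from (G) serves for the whole of $\QM(Z)$. By
Lemma~\ref{lem:H_to_K}, it suffices to show that $H_f(x)\le4\eta(\eta(\eta(2)))$ for $x\in D_f$.

We take $r_n\to0$ with $L_{r_n}(x)/l_{r_n}(x)\to H_f(x)$, fix $o\ne x$, and put
$$s_n=L_{r_n}(x),\quad\gamma_n=\gamma_{x,r_n},\quad\gamma_n'=\gamma_{f(x),s_n},\quad
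f_n=\gamma_n'\circ f\circ\gamma_n^{-1}.$$
The maps $f_n$ are quasi-M\"obius with a common distortion function. The image under $f$ of the
triple defining $\gamma_n$ contains $f(x)$ and has mutual distances comparable to $s_n$. By
Lemma~\ref{lem:elevator}(b), its image under $\gamma_n'$ is $c$-separated with $c>0$ independent
of $n$. Thus after passing to a subsequence, $f_n$ converge uniformly to a quasi-M\"obius
embedding $f_\infty$.

We show that $f_\infty$ is surjective. Take $z\in Z$, $L\ge2$, and let $z_n$ be the preimage of
$z$ under $\gamma_n'$. If $z_n\in B(f(x),Ls_n)$, then $z_n$ is at distance $o(s_n)$ from $f(Z)$,
because $f(x)$ is a density point. By Lemma~\ref{lem:elevator}(c), $z$ is then at distance $o(1)$
from $f_n(Z)$. Otherwise, for large $n$, the distance between $z$ and $\gamma_n'(f(o))\in f_n(Z)$
is at most $\eta(4/L)/\de$ by Lemma~\ref{lem:elevator}(a). Since $L$ is arbitrary,
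$z\in f_\infty(Z)$. Therefore, $f_\infty\in\QM(Z)$ is $\eta$-quasi-M\"obius.

Now, we take $y_n$, $y_n'$ with $|xy_n|<r_n\le|xy_n'|$ and
$$|f(x)f(y_n)|\ge L_{r_n}(x)/2,\qquad |f(x)f(y_n')|=l_{r_n}(x).$$
By quasisymmetry, $|xy_n|$ and $|xy_n'|$ are comparable to $r_n$. For $q_n=(x,o,y_n,y_n')$ and
large $n$ we have
$$\crr(q_n)\le2,\qquad\crr(f(q_n))\ge\frac{L_{r_n}(x)}{4\,l_{r_n}(x)}.$$
We may assume that $\gamma_n(q_n)$ converge to a 4-tuple $q$. By Lemma~\ref{lem:elevator}(b), the
four distances that enter $\crr(q)$ are positive, and $\crr(q)\le\eta(2)$. Since
$\gamma_n'(f(q_n))\to f_\infty(q)$, we obtain
$$\limsup_{n\to\infty}\crr(f(q_n))\le\eta(\crr(f_\infty(q)))\le\eta(\eta(\eta(2))).\qedhere$$
\end{proof}

\subsection{Analytic dimension one}
\label{subsect:one}

By Cheeger's theorem \cite{Ch99}, $Z$ is covered up to a null set by countably many {\em charts}
$(V,\psi)$. Here $V$ has positive measure, $\psi:Z\to\R^k$ is Lipschitz, $k\ge1$, and every
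Lipschitz function $u$ is differentiable at almost every $x\in V$. The last means that there is
a unique linear function $Du(x)$ with
$$u(y)-u(x)=Du(x)(\psi(y)-\psi(x))+o(|xy|).$$
The analytic dimension of $Z$ is the largest $k$ that occurs.

\begin{pro}\label{pro:one}
If the analytic dimension of $Z$ is one, then there is $K$ such that every quasisymmetric
embedding $f:Z\to Z$ is $K$-quasiconformal.
\end{pro}

\begin{proof}
Let $E_j$, $j\in\N$, be the closed set of those $x$ for which
$$|xy|/j\le|f(x)f(y)|\le j|xy|\quad\text{for all } y\in Z.$$
For $x\in D_f$, the quantity $L_t(x)$ is comparable to $t$ as $t\to0$ by (A) and
Lemma~\ref{lem:sobolev}. Since $l_t\ge L_t/\eta_f(1)$, the sets $E_j$ cover $D_f$. By
Lemma~\ref{lem:H_to_K}, it suffices to show that $H_f\le C_0^2$ almost everywhere on each $E=E_j$.

The map $f:E\to E'=f(E)$ is bi-Lipschitz, thus it preserves null sets in both directions. Let
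$u_i$ be the distance functions from the points of a countable dense subset of $Z$. We extend
$u_i\circ f$ from $E$, and $u_i\circ f^{-1}$ from $E'$, to $j$-Lipschitz functions $v_i$ and $w_i$
on $Z$. For almost every $x\in E$ and $x'=f(x)$ the following holds:
\begin{itemize}
\item $x$, $x'$ are density points of $E$, $E'$ respectively;
\item $x'$ lies in a chart $(V,\psi)$, $\psi:Z\to\R$, and all $u_i$, $w_i$ are differentiable at $x'$;
\item the conclusion of Lemma~\ref{lem:family} holds for $(v_i)$ at $x$ and for $(w_i)$ at $x'$.
\end{itemize}

We write $\Lip_E$ when the upper limit is taken along $E$. At a density point of a set, such a
restriction does not change $\Lip$ of a Lipschitz function. By uniqueness of the differential,
$\Lip\psi(x')>0$, and hence
$$a=\Lip_E(\psi\circ f)(x)/\Lip\psi(x')$$
is a positive number. Since the chart is one-dimensional, every Lipschitz function $u$
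differentiable at $x'$ satisfies
$$\Lip_E(u\circ f)(x)=|Du(x')|\,\Lip_E(\psi\circ f)(x)=a\Lip u(x').$$
For $u=u_i$ this gives $\Lip v_i(x)\le a$, and for $u=w_i$ this gives $\Lip w_i(x')\le1/a$.

For $y\in E$ we have $|f(x)f(y)|=\sup_i|v_i(x)-v_i(y)|$ and $|xy|=\sup_i|w_i(x')-w_i(f(y))|$.
Thus by Lemma~\ref{lem:family}
$$a/C_0-o(1)\le|f(x)f(y)|/|xy|\le C_0a+o(1)$$
as $y\to x$ in $E$. An arbitrary $y\in Z$ is at distance $o(|xy|)$ from some $y'\in E$, and then
$|f(y)f(y')|\le j|yy'|=o(|xy|)$. Hence the same estimate holds as $y\to x$ in $Z$, and
$H_f(x)\le C_0^2$.
\end{proof}

\section{Invariant energy and a maximal map}
\label{sect:energy}

In this section and in sect.~\ref{subsect:below}, $S$ is a semigroup as in
Theorem~\ref{thm:semigroup}.

\subsection{Energy}

We remove the constant $K$ from (\ref{eq:chain}) by taking an envelope. This plays the role of
the invariant conformal structure of a uniformly quasiconformal group, see \cite{Tu86}.

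For $u\in W$, let $\Ga_u$ be the least Borel measure on $Z$ which dominates all the measures
$f_*(g_{u\circ f}^Q\,\mu)$, $f\in S$. Since $S$ contains the identity, (\ref{eq:chain}) gives
$$g_u^Q\,\mu\le\Ga_u\le Kg_u^Q\,\mu.$$
We define the {\em energy} of $u$ by $\cE(u)=\Ga_u(Z)$. Clearly, $\cE(tu)=t^Q\cE(u)$ for $t\ge0$.

\begin{lem}\label{lem:energy}
For all $u\in W$ and $f\in S$ we have
$$\cE(u\circ f)\le\cE(u)-\int_{Z\sm f(Z)}g_u^Q\,d\mu.$$
\end{lem}

\begin{proof}
Let $h\in S$ and $m=g_{u\circ f\circ h}^Q\,\mu$. Since $f$ is injective and $f\circ h\in S$, for
every Borel set $A$ we have
$$h_*m(A)=(f\circ h)_*m(f(A))\le\Ga_u(f(A)).$$
The right hand side is a measure as a function of $A$, thus it dominates $\Ga_{u\circ f}$.
Therefore, $\cE(u\circ f)\le\Ga_u(f(Z))=\cE(u)-\Ga_u(Z\sm f(Z))$.
\end{proof}

\subsection{Closure of the semigroup}

We consider Borel maps $\Phi:Z\to Z$ up to equality almost everywhere, with the distance
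$\int|\Phi(x)\Phi'(x)|\,d\mu(x)$. Let $\overline S$ be the closure of $S$ in this metric space,
and let $\cP\sub\overline S$ be the set of nonconstant maps. Elements of $\cP$ need not be
continuous or injective. Note that $f\circ\Phi\in\cP$ for $f\in S$, $\Phi\in\cP$.

\begin{lem}\label{lem:closure}
The space $\overline S$ is compact. For every $\Phi\in\cP$, the measure $\nu=\Phi_*\mu$ has no
atoms and is not singular with respect to $\mu$.
\end{lem}

\begin{proof}
Let $u_i$ be the distance functions from the points of a countable dense subset of $Z$, and let
$f_n\in S$. Then $\rho_{f_n}$ is a weak upper gradient of $u_i\circ f_n$, and
$\int\rho_{f_n}^Q\,d\mu\le K$. By sect.~\ref{subsect:poincare}(i), along a subsequence all the
functions $u_i\circ f_n$ converge almost everywhere. Then $f_n$ converge almost everywhere. Thus
$\overline S$ is compact.

Now, let $f_n\to\Phi\in\cP$ almost everywhere. We apply (\ref{eq:poincare}) with $B=Z$ to
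$u\circ f_n$, use (\ref{eq:chain}), and pass to the limit. This gives
$$\iint|u(x)-u(y)|\,d\nu(x)\,d\nu(y)\le C\Big(K\int g_u^Q\,d\mu\Big)^{1/Q}$$
for all $u\in W$. For $u=\chi_{p,\ep}$ and $\ep\to0$ we obtain $\nu(\{p\})(1-\nu(\{p\}))=0$. Since
$\Phi$ is nonconstant, $\nu(\{p\})=0$.

We may assume that $\rho_{f_n}$ converge weakly in $L^Q$ to some $\rho$. One of the functions
$u_i\circ\Phi$ is nonconstant, thus $\rho\ne0$ by sect.~\ref{subsect:poincare}(ii). For any
continuous $\varphi\ge0$, the functions $(\varphi\circ f_n)^{1/Q}\rho_{f_n}$ converge weakly to
$(\varphi\circ\Phi)^{1/Q}\rho$. Hence
$$\int(\varphi\circ\Phi)\,\rho^Q\,d\mu\le\liminf_{n\to\infty}\int(\varphi\circ f_n)\,\rho_{f_n}^Q\,d\mu
\le K\int\varphi\,d\mu.$$
Thus the nonzero measure $\Phi_*(\rho^Q\mu)$ is absolutely continuous with respect to both $\mu$
and $\nu$. Therefore, $\mu$ and $\nu$ are not mutually singular.
\end{proof}

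The next lemma replaces the balancing of a measure on the sphere by a M\"obius transformation,
which goes back to Hersch \cite{He70}.

\begin{lem}\label{lem:balance}
There is $c_0>0$ such that for every probability measure $\nu$ on $Z$ without atoms there is
$\gamma\in G$ with
$$\iint|\gamma(x)\gamma(y)|\,d\nu(x)\,d\nu(y)\ge c_0.$$
\end{lem}

\begin{proof}
By (A), there is $N$ such that every ball of radius $4r$ is covered by $N$ balls of radius $r$.
The function $m(r)=\sup_x\nu(B(x,r))$ tends to zero with $r$, and $m(2)=1$. Let $r\le1/2$ be the
largest integer power of 2 with $m(2r)\le1/2$. Then $m(4r)>1/2$, and there is $x$ with
$\nu(B(x,r))>1/(2N)$. On the other hand, $\nu(Z\sm B(x,2r))\ge1/2$. By
Lemma~\ref{lem:elevator}(b), the images of these two sets under $\gamma_{x,r}$ are at distance at
least $c(2)$.
\end{proof}

\subsection{A maximal map}

For $v\in L^1(\mu)$ and $\Phi\in\overline S$ we put
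$$e(v,\Phi)=\inf_{u\in W}\Big\{\cE(u)+\int|u\circ\Phi-v|\,d\mu\Big\}.$$
Then $0\le e(v,\Phi)\le\|v\|_1$, and $e$ is 1-Lipschitz in $v$. It is upper semicontinuous in
$\Phi$ as an infimum of continuous functions. By Lemma~\ref{lem:energy},
\begin{equation}\label{eq:monotone}
e(v,f\circ\Phi)\ge e(v,\Phi)\quad\text{for all } f\in S.
\end{equation}
We say that $\Phi\in\cP$ is {\em maximal} if equality holds in (\ref{eq:monotone}) for all
$f\in S$ and all $v\in L^1(\mu)$.

\begin{pro}\label{pro:maximal}
There is a maximal map $\Phi\in\cP$.
\end{pro}

\begin{proof}
We take a dense sequence $v_i$ in $L^1(\mu)$ and consider the function
$$M(\Phi)=\sum_{i\ge1}2^{-i}\frac{e(v_i,\Phi)}{1+\|v_i\|_1},$$
which is bounded and upper semicontinuous on $\overline S$. Let $\Phi_n\in\cP$ be a sequence with
$M(\Phi_n)\to\sup_{\cP}M$. By (\ref{eq:monotone}), composing $\Phi_n$ with elements of $G$ does not
decrease $M(\Phi_n)$. Thus by Lemmas~\ref{lem:closure} and \ref{lem:balance} we may assume that
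$$\iint|\Phi_n(x)\Phi_n(y)|\,d\mu(x)\,d\mu(y)\ge c_0,$$
and that $\Phi_n$ converge to some $\Phi\in\overline S$. The limit satisfies the same inequality,
hence $\Phi\in\cP$. By semicontinuity, $M(\Phi)=\sup_{\cP}M$.

For $f\in S$ we have $f\circ\Phi\in\cP$, so $M(f\circ\Phi)\le M(\Phi)$. This forces equality in
(\ref{eq:monotone}) for every $v_i$, and then for every $v$.
\end{proof}

\begin{cor}\label{cor:extension}
Let $\Phi$ be maximal, $\nu=\Phi_*\mu$, and let $w:Z\to[0,1]$ be Lipschitz. Then for every $f\in S$
and $0<\ep<1$ there is $u\in W$, $0\le u\le1$, such that
$$\int_Z g_u^Q\,d\mu\le\cE(w)+1,\qquad\int_{Z\sm f(Z)}g_u^Q\,d\mu\le\ep,\qquad
\int|u-w|\,d(f_*\nu)\le\ep.$$
\end{cor}

\begin{proof}
We take $t>0$ with $t^{Q-1}(\cE(w)+1)\le\ep$ and put $v=t\,w\circ f\circ\Phi$,
$e=e(v,f\circ\Phi)$. Using $tw$ as a test function, we see that $e\le t^Q\cE(w)$. Choose $u\in W$ with
$$t^Q\cE(u)+tI\le e+\ep t^Q,\quad\text{where } I=\int|u-w|\,d(f_*\nu).$$
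Then $\cE(u)\le\cE(w)+1$ and $I\le\ep$. By maximality, $e=e(v,\Phi)$. Using $t\,u\circ f$ as a test
function for $e(v,\Phi)$, we obtain from Lemma~\ref{lem:energy}
$$e\le t^Q\cE(u\circ f)+tI\le e+\ep t^Q-t^Q\int_{Z\sm f(Z)}g_u^Q\,d\mu.$$
This gives the second estimate. Truncation of $u$ to the segment $[0,1]$ preserves all three estimates.
\end{proof}

\section{Embeddings have no holes}
\label{sect:holes}

\subsection{Estimate from below}
\label{subsect:below}

Corollary~\ref{cor:extension} controls $u$ only with respect to the measure $f_*\nu$. Here we
show that, using the action of $G$, one can spread this control over the whole image of an embedding.

\begin{lem}\label{lem:spread}
Let $F\in S$, and let $A\sub Z$ be a Borel set with $\mu(A)>0$. Then there are $\gamma_n\in G$ and
$p_\infty\in F(Z)$ such that the measures
$$\si_n=(f_n)_*(1_A\,\rho_{f_n}^Q\,\mu)\le K\mu,\qquad f_n=F\circ\gamma_n,$$
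have the following property. For every $p\in F(Z)\sm\{p_\infty\}$ there is $c>0$ such that for all
sufficiently small $t>0$
$$\liminf_{n\to\infty}\si_n(B(p,t))\ge c\,t^Q.$$
\end{lem}

\begin{proof}
Let $x$ be a density point of $A$, $r_n\to0$ and $\gamma_n=\gamma_{x,r_n}$. The maps $f_n\in S$ are
quasi-M\"obius with a common distortion function $\theta$. We fix $o\ne x$ and assume, passing to a
subsequence, that $f_n(o)\to p_\infty$.

Given $p\in F(Z)\sm\{p_\infty\}$, we put $\beta=|pp_\infty|/2$ and fix $0<\tau\le\beta/2$. Since
$F(Z)$ is connected, there is $p'\in F(Z)$ with $|pp'|=\tau$. For large $n$, both $p$ and $p'$ are at
distance at least $\beta$ from $f_n(o)$. Let
$$y_n=f_n^{-1}(p),\quad y_n'=f_n^{-1}(p'),\quad s_n=|y_ny_n'|,\quad B_n=B(y_n,2s_n).$$
The points $\gamma_n(y_n)$, $\gamma_n(y_n')$ do not depend on $n$, and they differ from each other
and from $\lim\gamma_n(o)$. By Lemma~\ref{lem:elevator}(a), $y_n$ and $y_n'$ are at distance $O(r_n)$
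from $x$. By Lemma~\ref{lem:elevator}(c), $s_n/r_n$ is bounded away from zero. Therefore,
$$\ep_n:=\mu(\la B_n\sm A)/\mu(\la B_n)\to0.$$

For large $n$ and $y\in\la B_n$ we have $\crr(y_n,o,y,y_n')\le2|y_ny|/s_n$, while the cross-ratio of
the image under $f_n$ is at least $\beta\,|pf_n(y)|/\tau$. The same is true with $y_n$, $y_n'$
interchanged. Thus
\begin{equation}\label{eq:local}
|pf_n(y)|\le\frac\tau\beta\,\theta\Big(\frac{2|y_ny|}{s_n}\Big),\qquad
|p'f_n(y)|\le\frac\tau\beta\,\theta\Big(\frac{2|y_n'y|}{s_n}\Big).
\end{equation}
In particular, $f_n(\la B_n)\sub B(p,t)$ for $t=2\tau\theta(4\la)/\beta$.

We choose $0<\kappa<1$ with $\theta(2\kappa)\le\beta/4$. By (\ref{eq:local}), the function
$y\mapsto|pf_n(y)|$ is at most $\tau/4$ on $B(y_n,\kappa s_n)$ and at least $3\tau/4$ on
$B(y_n',\kappa s_n)$. We apply (P) to this function on $B_n$, split $\la B_n$ into its parts inside
and outside $A$, and use H\"older's inequality on each part. This gives
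$$c_1\tau\le s_n\Big(\fint_{\la B_n}\rho_{f_n}^P\,d\mu\Big)^{1/P}
\le C\Big(\int_{A\cap\la B_n}\rho_{f_n}^Q\,d\mu\Big)^{1/Q}+C\,\ep_n^{\frac1P-\frac1Q}K^{1/Q},$$
where $c_1>0$ and $C$ are independent of $\tau$ and $n$. The last term tends to zero because $P<Q$.
Hence $\liminf\si_n(B(p,t))\ge(c_1\tau/C)^Q$, and the ratio $\tau/t$ does not depend on $\tau$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:semigroup}]
Assume that some $F\in S$ is not surjective. Let $U$ be a connected component of $Z\sm F(Z)$. Then
$U$ is open and $\partial U\sub F(Z)$. By Lemma~\ref{lem:sobolev}, $0<\mu(U)<1$.

The set $\partial U$ is infinite. Indeed, otherwise the Lipschitz functions
$$1_U\cdot\max\Big\{0,\ 1-\sum_{p\in\partial U}\chi_{p,\ep}\Big\}$$
converge to $1_U$ in $L^1$ as $\ep\to0$, while their upper gradients tend to zero in $L^Q$ by
sect.~\ref{subsect:poincare}(iii). This contradicts (\ref{eq:poincare}) for $B=Z$.

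Let $\Phi$ be a maximal map, see Proposition~\ref{pro:maximal}, and $\nu=\Phi_*\mu$. By
Lemma~\ref{lem:closure}, there is a Borel set $A$ with $\mu(A)>0$ such that $1_A\mu$ is absolutely
continuous with respect to $\nu$. We take $f_n$, $\si_n$ and $p_\infty$ from Lemma~\ref{lem:spread}.
Then $f_n(Z)=F(Z)$, and $\si_n$ is absolutely continuous with respect to $(f_n)_*\nu$. We choose
distinct points $p_0$, $p_1\in\partial U\sm\{p_\infty\}$ and put $w(x)=|p_0x|$.

For each $n$ we apply Corollary~\ref{cor:extension} to $w$ and $f_n$ with sufficiently small $\ep$.
Using absolute continuity, we obtain $u_n\in W$, $0\le u_n\le1$, with
$$\int_Zg_{u_n}^Q\,d\mu\le\cE(w)+1,\qquad\int_Ug_{u_n}^Q\,d\mu\le\frac1n,\qquad
\int|u_n-w|\,d\si_n\le\frac1n.$$
After passing to a subsequence, $u_n\to u$ in $L^1$ and $g_{u_n}\to g$ weakly in $L^Q$. We may also
assume that the densities $d\si_n/d\mu\le K$ converge in the weak$^*$ topology of $L^\infty$ to the
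density of a measure $\si\le K\mu$. Then
$$\int|u-w|\,d\si=\lim_{n\to\infty}\int|u-w|\,d\si_n
\le\lim_{n\to\infty}\Big(K\|u-u_n\|_1+\frac1n\Big)=0,$$
that is, $u=w$ almost everywhere with respect to $\si$.

The pair $(u,g)$ satisfies (\ref{eq:poincare}), and $g=0$ almost everywhere on $U$. Let $a$ be the
constant given by Lemma~\ref{lem:trace}. Since $w(p_0)\ne w(p_1)$, for one of these two points $p$
we have $b:=|w(p)-a|>0$. For all small $t$, Lemma~\ref{lem:spread} now gives
$$\int_{B(p,t)}|u-a|\,d\mu\ge\frac1K\int_{B(p,t)}|w-a|\,d\si\ge\frac b{2K}\,\si(B(p,t))
\ge\frac{bc}{2K}\,t^Q.$$
In view of (A), this contradicts Lemma~\ref{lem:trace}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $S$ be the semigroup of all quasisymmetric embeddings $Z\to Z$. In cases (2) and (3), it satisfies
the assumptions of Theorem~\ref{thm:semigroup} by Propositions~\ref{pro:one} and \ref{pro:uniform}
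respectively. Hence all of its elements are surjective.

Let $k$ be the analytic dimension of $Z$. By \cite[Theorem~1.1 and Remark~1.3]{Da15}, we have $k\le Q$,
and if $k=Q$, then some tangent space of $Z$ is bi-Lipschitz equivalent to $\R^k$. For a compact,
doubling, uniformly perfect space with an action as in (G), the one-point compactification of any
tangent space is homeomorphic to the space itself, see \cite[sect.~5]{BK02}. Thus if $k=Q$, then $Z$ is
a sphere, and all of its self-embeddings are surjective by invariance of domain. In case (1) we have
either $k=1$ or $k=Q=2$, and both possibilities are covered. This also justifies Remark~\ref{rem:open}.

Finally, a quasi-isometric embedding $\varphi:G\to G$ induces a quasisymmetric embedding of $Z$, see
\cite[Chapter~5]{BS07}, which is surjective by the above. Every element of $G$ lies at uniformly bounded
distance from a geodesic ray issuing from $\varphi(1)$. By surjectivity, this ray has the same ends as
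the image under $\varphi$ of a ray issuing from $1$. By stability of quasi-geodesics, it lies in a uniform
neighborhood of $\varphi(G)$. Hence $\varphi(G)$ is cobounded, and $\varphi$ is a quasi-isometry.
\end{proof}

\end{document}
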